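\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\Cone}{\operatorname{Cone}}

\title{Maximal assembly and the Dirac morphism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

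\begin{abstract}
In this paper, we prove that a countable group satisfies the Baum--Connes
conjecture with coefficients for maximal crossed products if and only if its
Dirac morphism is invertible in equivariant $E$-theory. In other words, the
maximal conjecture is equivalent to the strong conjecture ``$\gamma=1$'' in
$E$-theory. This follows from a Whitehead-type theorem: a morphism in
equivariant $E$-theory is invertible as soon as it induces isomorphisms on the
$K$-theory of maximal crossed products with all coefficients. We assume neither
exactness, nor nuclearity, nor a universal coefficient theorem.
\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

The Baum--Connes conjecture~\cite{BCH} describes the $K$-theory of crossed
products in terms of proper actions. We use the form given to it by Meyer and
Nest~\cite{MN}. Let $G$ be a countable discrete group, and write $\otimes$ and
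$\rtimes$ for the maximal tensor product and the maximal crossed product. There
exist a separable $G$-$C^*$-algebra $\sP$, built from algebras induced from
finite subgroups, and an element $\sd\in KK^G(\sP,\CC)$ which becomes invertible
on every finite subgroup. It is called the \emph{Dirac morphism}. The
\emph{maximal assembly map} with coefficients in $A$ is the homomorphism
\[
\mu_A\colon K_*((\sP\otimes A)\rtimes G)\to K_*(A\rtimes G)
\]
induced by $\sd$. We say that $G$ satisfies the \emph{maximal conjecture} if
$\mu_A$ is bijective for every separable $G$-$C^*$-algebra $A$.

The standard way to prove this is Kasparov's Dirac--dual Dirac
method~\cite{Kas}, in which one constructs an inverse of $\sd$. It is enough to
find the inverse in the category $E^G$ of Guentner, Higson and
Trout~\cite{GHT}, the equivariant version of the Connes--Higson
$E$-theory~\cite{CH}. If it exists, we say that $G$ satisfies the \emph{strong
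conjecture in $E$-theory}, or that $\gamma=1$ in $E^G$. Higson and
Kasparov~\cite{HK} proved this for groups with the Haagerup property, and did so
in $KK^G$ as well.

The strong conjecture says something about every functor on $E^G$, whereas the
maximal conjecture concerns a single functor. Whether the latter implies the
former has, to our knowledge, remained open, and there are two reasons for doubt.
First, the implication fails for reduced crossed products. An infinite
hyperbolic group with property~(T) satisfies the reduced conjecture with
coefficients~\cite{Laf}, but its Kazhdan projection prevents $\sd$ from being
invertible. Second, $K$-theory alone does not detect equivalences even when $G$
is trivial, by the examples of Skandalis~\cite{Ska}. The known remedies are to
assume the universal coefficient theorem for the algebras involved, as
in~\cite{MN}, or to test against all continuous homology theories at once, as
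Bunke and D\"unzinger do in~\cite{BD}.

In this paper we show that the two conjectures are nevertheless equivalent for
every countable group. For a separable $G$-$C^*$-algebra $D$, consider the functor
\[
K^D_*(A)\coloneqq K_*((D\otimes A)\rtimes G).
\]
We prove that a morphism of $E^G$ is annihilated by all these functors exactly
when it is a phantom, and hence that it is inverted by all of them exactly when
it is invertible. The equivalence of the conjectures is the special case of the
morphism $\sd$. Our argument produces asymptotic homomorphisms which need not be
completely positive, so it does not decide whether the maximal conjecture also
implies $\gamma=1$ in $KK^G$.

The link between $E$-theory and $K$-theory is provided by \emph{controlled
unitaries}: almost unitary matrices over a crossed product which are supported on
a finite subset of $G$ and obey prescribed linear constraints. They are relatives
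of the cycles of quantitative $K$-theory~\cite{OY} and controlled
$KK$-theory~\cite{WY}. For suitable constraints, a homotopy of controlled
unitaries encodes an approximate equivariant homotopy of $*$-homomorphisms. On
the other hand, for each set of constraints we construct a \emph{test algebra}
$D$ such that an equality in $K^D_*$ forces a homotopy of controlled unitaries.

Several ingredients are borrowed. The encoding uses Paulsen's off-diagonal
trick~\cite{Pau}, Takai duality~\cite{Tak}, and the familiar principle that a
product of unitaries can be recognized from a small matrix containing it
(cf.~\cite{Wal}). The analysis of the test algebras uses the linearization trick
of Higman~\cite{Hig} and Atiyah--Bott~\cite{AB}, together with a $C^*$-algebraic
form of the quadratic separation arguments of robust control
theory~\cite{MT,IH}. The passage from approximate homotopies to $E^G$ relies on
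the main theorem of~\cite{BD}.

The sections are arranged as follows. Section~\ref{sec:prelim} collects what we
need about $E^G$, phantom morphisms and the Dirac morphism.
Section~\ref{sec:control} introduces controlled unitaries and relates them to
phantoms. In Section~\ref{sec:main} we construct the test algebras, prove the
main theorem, and apply it to assembly maps; the applications in
Section~\ref{subsec:appl} can be read directly after
Section~\ref{sec:prelim}. Section~\ref{sec:tech} supplies a postponed
injectivity result for the $K$-theory of HNN extensions.

\section{Equivariant $E$-theory}\label{sec:prelim}

Throughout the paper, $G$ is a countable discrete group, and a
\emph{$G$-algebra} is a $C^*$-algebra with an action of $G$. We denote by:
\begin{itemize}
\item $u_g$ the canonical unitaries implementing the action in a crossed product;
\item $A^+$ the algebra $A$ with a new unit adjoined, and
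$\varphi^+\colon A^+\to B^+$ the unital extension of $\varphi\colon A\to B$;
\item $\Sigma A$ the suspension of $A$, that is, the $A$-valued $C_0$-functions on
an open interval, and $\Cone(A)\coloneqq C_0([0,1),A)$ its cone;
\item $\KK$ the compact operators on $\ell^2(G)$, with matrix units $e_{h,k}$ and
the action $g(e_{h,k})=e_{gh,gk}$.
\end{itemize}
We write $x>0$ if $x$ is positive and invertible. Elements of the form $au_g$ are
called \emph{homogeneous of degree $g$}, and a linear map is \emph{graded} if it
sends homogeneous elements to homogeneous elements of the same degree.

\subsection{Basic properties}

The objects of $E^G$ are the separable $G$-algebras. We use the following
standard facts~\cite{GHT,BD}.
\begin{itemize}
\item $E^G$ is a triangulated category in which $\Sigma$ is the inverse of the
translation and $c_0$-sums are countable coproducts. There is a canonical exact
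functor $KK^G\to E^G$ preserving coproducts.
\item Equivariant homotopy equivalences and corner embeddings $A\to M_k(A)$ are
invertible, and $A$ is naturally isomorphic to $A\otimes\KK$.
\item Every equivariant extension $0\to I\to Z\to A\to0$ gives an exact triangle.
Its boundary morphism $\Sigma A\to I$ is natural in the extension, and it is
invertible for $0\to\Sigma A\to\Cone(A)\to A\to0$.
\item For every separable $G$-algebra $D$, the functor
$K^D_*\coloneqq K_*((D\otimes-)\rtimes G)$ is a homological functor on $E^G$ which
preserves countable coproducts.
\end{itemize}

\begin{lem}\label{lem:strict}
Every morphism of $E^G$ is isomorphic, as an arrow, to the class of an
equivariant $*$-homomorphism.
\end{lem}

\begin{proof}
After suspending and stabilizing, the morphism is given by an equivariant
$*$-homomorphism $\psi\colon A\to C_b([1,\infty),B)/C_0([1,\infty),B)$. Let $A'$
be the separable $G$-algebra of pairs $(a,f)$ such that $f$ represents $\psi(a)$.
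The projection $A'\to A$ has contractible kernel, so it is invertible in $E^G$.
Its composite with $\psi$ is homotopic to the $*$-homomorphism
$(a,f)\mapsto f(1)$.
\end{proof}

\subsection{Compact and phantom morphisms}

\begin{defn}
A morphism $f\colon A'\to A$ of $E^G$ is \emph{compact} if for every morphism from
$A$ to the homotopy colimit of a sequence $Z_1\to Z_2\to\cdots$, its composite
with $f$ factors through some $Z_n$. A morphism $x\colon A\to B$ is a
\emph{phantom} if $x\circ f=0$ for every compact $f\colon A'\to A$.
\end{defn}

These are the weakly compact morphisms and the strong phantoms of~\cite{BD}. Both
classes are two-sided ideals, and both are preserved and reflected by $\Sigma$.
The next theorem is part of the statement that $E^G$ is compactly assembled and
of its consequences.

\begin{thm}[Bunke--D\"unzinger~\cite{BD}]\label{thm:BD}
Every object of $E^G$ is the homotopy colimit of a sequence of compact
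morphisms. The composite of two phantoms is zero.
\end{thm}

Phantoms will arise from approximate null-homotopies.

\begin{lem}\label{lem:criterion}
Let $\psi\colon A\to B$ be an equivariant $*$-homomorphism of separable
$G$-algebras, let $k_n\geq1$, and set
$\psi_n\coloneqq\psi\oplus0\colon A\to M_{k_n}(B)$. Suppose that there is an
equivariant $*$-homomorphism
\[
\Phi\colon A\to\prod_n\Cone(M_{k_n}(B))\Big/\bigoplus_n\Cone(M_{k_n}(B))
\]
whose evaluation at $0$ is the class of $(\psi_n)_n$. Then $\psi$ is a phantom.
\end{lem}

\begin{proof}
Let $Z$ be the $G$-algebra of pairs $(a,(f_n)_n)$ such that $(f_n)_n$ represents
$\Phi(a)$ and $f_n(0)=\psi_n(a)$ for all $n$. Any representative of $\Phi(a)$ can
be brought to this form by adding the null sequence
$s\mapsto(1-s)(\psi_n(a)-f_n(0))$. We thus have an extension of separable
$G$-algebras
\[
0\to\bigoplus_n\Sigma M_{k_n}(B)\to Z\to A\to0.
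\]
Let $\partial$ be its boundary morphism. The $n$th coordinate maps this extension
to the cone extension of $M_{k_n}(B)$, so the $n$th component of $\partial$ is
$\Sigma\psi$ followed by an isomorphism. If $f\colon A'\to\Sigma A$ is compact,
then $\partial\circ f$ factors through a finite sum, and its $n$th component
vanishes for large $n$. Hence $\Sigma\psi\circ f=0$.
\end{proof}

\subsection{The Dirac morphism}

Let $\langle\mathcal{CI}\rangle\subset KK^G$ be the localizing subcategory
generated by the $G$-algebras induced from finite subgroups. A morphism of $KK^G$
is a \emph{weak equivalence} if it is invertible in $KK^H$ for every finite
subgroup $H\subset G$.

\begin{thm}[Meyer--Nest~\cite{MN}]\label{thm:MN}
For every separable $G$-algebra $A$ there is a weak equivalence
$\widetilde A\to A$ with $\widetilde A\in\langle\mathcal{CI}\rangle$, unique up to
isomorphism. The induced map $K_*(\widetilde A\rtimes G)\to K_*(A\rtimes G)$ is
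naturally isomorphic to the Baum--Connes assembly map for the maximal crossed
product.
\end{thm}

The Dirac morphism $\sd\colon\sP\to\CC$ is the case $A=\CC$. The functor
$-\otimes A$ on $KK^G$ is exact and preserves coproducts, induced algebras and
weak equivalences. So $\sd\otimes A$ may serve as $\widetilde A\to A$, which
justifies the definition of $\mu_A$ in the introduction. Let $\sN$ be the cone of
$\sd$. Tensoring with $\sN$ commutes with induction, and therefore
\begin{equation}\label{eq:N}
\sN\otimes A\cong0\qquad\text{for all }A\in\langle\mathcal{CI}\rangle.
\end{equation}

\section{Controlled unitaries}\label{sec:control}

In this section we define controlled unitaries and show that a $*$-homomorphism
which acts trivially on them is a phantom.

\subsection{Control systems}

\begin{defn}
A \emph{control system} $\sS$ consists of an integer $m\geq1$ and subspaces
$\sS_g\subset M_m$, $g\in G$, such that $1\in\sS_e$, $\sS_g^*=\sS_{g^{-1}}$, and
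$\sS_g=0$ for all but finitely many $g$. For a unital $G$-algebra $C$, set
\[
\cA(C)\coloneqq M_m\otimes(C\rtimes G),\qquad
\sS(C)\coloneqq\spn\{v\otimes cu_g\mid g\in G,\ v\in\sS_g,\ c\in C\}\subset\cA(C).
\]
\end{defn}

We identify $c\in C$ with $1\otimes c$, so that $\sS(C)$ is a self-adjoint
$C$-bimodule containing $C$. It is functorial for unital equivariant
$*$-homomorphisms. Note that $M_k(\sS(C))=\sS(M_k(C))$, and that a continuous map
from a compact space $T$ to $\sS(C)$ is the same as an element of $\sS(C(T,C))$.

\begin{defn}
An element $W$ is an \emph{$\varepsilon$-unitary} if
$\|W^*W-1\|\leq\varepsilon$ and $\|WW^*-1\|\leq\varepsilon$. Two unitaries
$X_0,X_1\in\sS(C)$ are \emph{stably $\varepsilon$-homotopic} if, for some $k$, the
matrices $X_0\oplus1$ and $X_1\oplus1$ are joined by a continuous path of
$\varepsilon$-unitaries in $M_k(\sS(C))$.
\end{defn}

For a matrix $x$ over $A^+\rtimes G$, let $x^\circ$ be its image under the map
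induced by $A^+\to\CC$. We may regard $x^\circ$ as a matrix over $B^+\rtimes G$ for
any $B$; it is the image of $x$ under the unital extension $0^+$ of the zero map
$A\to B$.

\begin{defn}
An equivariant $*$-homomorphism $\varphi\colon A\to B$ is \emph{trivial on
controlled unitaries} if $\varphi^+(X)$ and $X^\circ$ are stably
$\varepsilon$-homotopic in $\sS(B^+)$ for every control system $\sS$, every unitary
$X\in\sS(A^+)$, and every $\varepsilon>0$.
\end{defn}

\subsection{From controlled homotopies to phantoms}

We first record the form of Takai duality that we need.

\begin{lem}\label{lem:takai}
Let $P$ and $Q$ be $G$-algebras, and let $\Psi$ be a graded $*$-homomorphism
between their algebraic crossed products. Write $\Psi(pu_g)=\Psi_g(p)u_g$. Then
\[
\widehat\Psi\colon P\otimes\KK\to Q\otimes\KK,\qquad
p\otimes e_{h,k}\mapsto h\bigl(\Psi_{h^{-1}k}(h^{-1}(p))\bigr)\otimes e_{h,k}
\]
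is an equivariant $*$-homomorphism, natural in $Q$. If $\Psi$ is induced by an
equivariant $\psi\colon P\to Q$, then $\widehat\Psi=\psi\otimes\id$.
\end{lem}

\begin{proof}
The identities $\Psi_g(p)\,g(\Psi_{g'}(p'))=\Psi_{gg'}(p\,g(p'))$ and
$\Psi_{g^{-1}}(g^{-1}(p^*))=g^{-1}(\Psi_g(p)^*)$ show that $\widehat\Psi$ is a
$*$-homomorphism on the matrices indexed by any finite subset of $G$. It is
therefore contractive and extends to $P\otimes\KK$. The other assertions are
visible from the formula.
\end{proof}

Fix a separable $G$-algebra $A$. By a countable iteration, choose a countable
$G$-invariant group $\Gamma_0$ of unitaries in $A^+$, with dense linear span, such
that
\begin{equation}\label{eq:closed}
y+i\sqrt{1-y^2}\in\Gamma_0\quad\text{for every self-adjoint contraction $y$ in the
$\mathbb{Q}[i]$-span of $\Gamma_0$.}
\end{equation}
Then $\Gamma\coloneqq\{wu_g\mid w\in\Gamma_0,\ g\in G\}$ is a group of homogeneous
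unitaries in $A^+\rtimes G$. Denote its linear span by $R$.

\begin{lem}\label{lem:relations}
Let $C$ be a unital $G$-algebra, let $\alpha,\beta\in C$ be self-adjoint, and let
$L\colon R\to C\rtimes G$ be a graded linear map such that for all $x,y\in\Gamma$,
\begin{equation}\label{eq:relations}
L(x)L(x)^*=1-\alpha^2,\qquad\alpha L(x)=-L(x)\beta,\qquad
L(1)^*L(y)=L(x)^*L(xy).
\end{equation}
Then there is a graded $*$-homomorphism
$\Psi\colon C_0(-1,1)\otimes(A^+\rtimes G)\to C\rtimes G$ such that
\begin{equation}\label{eq:Psi}
\Psi\bigl((1-r^2)f\otimes x\bigr)=f(\alpha)L(x)L(1)^*
\qquad\text{for }f\in C[-1,1],\ x\in R,
\end{equation}
where $r$ is the coordinate on $[-1,1]$.
\end{lem}

\begin{proof}
Set $\chi(x)\coloneqq L(x)L(1)^*$ and $\kappa\coloneqq\chi(1)=1-\alpha^2\geq0$. By
the second relation, $\chi(x)$ commutes with $\alpha$. The first and third
relations give, for $x,y\in\Gamma$,
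\[
\chi(x)\chi(y)=\kappa\chi(xy),\qquad\chi(x)\chi(x)^*=\kappa^2.
\]
Represent $C\rtimes G$ faithfully on a Hilbert space $H$, and let $H_0$ be the
closure of $\kappa H$. Each $\chi(x)$ is reduced by $H_0$ and vanishes on its
complement. By the second identity, there is a unique coisometry $\pi(x)$ on $H_0$
with $\chi(x)=\kappa\pi(x)$, and it commutes with $\alpha$. By the first identity,
$\pi$ is a unitary representation of $\Gamma$. Since $\chi$ is linear and $\kappa$
is injective on $H_0$, the map $\pi$ extends to a $*$-representation of $R$.

Every $y$ as in~\eqref{eq:closed} is the real part of an element of $\Gamma_0$, so
$\|\pi(y)\|\leq1$. Applying this to rational multiples of $z^*z$, we obtain
$\|\pi(z)\|\leq\|z\|$ for $z$ in the $\mathbb{Q}[i]$-span of $\Gamma_0$, and then,
by approximating the coefficients, for $z$ in its complex span. Thus $\pi$ extends
to a covariant representation of $(A^+,G)$, and hence to $A^+\rtimes G$.

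Define $\Psi(f\otimes x)\coloneqq f(\alpha)\pi(x)$, extended by zero on the
complement of $H_0$. This is a $*$-homomorphism satisfying~\eqref{eq:Psi}. By
density, that formula shows that $\Psi$ maps $C_0(-1,1)\otimes A^+u_g$ into the
closed subspace $Cu_g$.
\end{proof}

\begin{prop}\label{prop:phantom}
Let $\varphi\colon A\to B$ be an equivariant $*$-homomorphism of separable
$G$-algebras. If $\varphi$ is trivial on controlled unitaries, then it is a phantom.
\end{prop}

\begin{proof}
Let $\Lambda_1\subset\Lambda_2\subset\cdots$ be finite sets with $1\in\Lambda_1$
and union $\Gamma$. Let $U_n$ be the block diagonal matrix whose blocks are the
unitaries
\[
(x)\quad\text{for }x\in\Lambda_n,\qquad\qquad
\frac1{\sqrt2}\begin{pmatrix}1&y\\x&-xy\end{pmatrix}\quad\text{for }x,y\in\Lambda_n.
\]
Let $R_n\subset R$ be the span of its entries. Choose a basis $\{b_i\}$ of $R_n$
with $b_i$ homogeneous of degree $g_i$, and write $U_n=\sum_iv_i\otimes b_i$ with
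scalar matrices $v_i$. The $v_i$ are linearly independent, because the entries of
$U_n$ span $R_n$. Set $V_g\coloneqq\spn\{v_i\mid g_i=g\}$, and define a control
system $\sS^n$ by
\[
\sS^n_g\coloneqq\begin{pmatrix}\delta_{g,e}\CC1&V_g\\
(V_{g^{-1}})^*&\delta_{g,e}\CC1\end{pmatrix}.
\]
Every self-adjoint element of $\sS^n(C)$ can be written uniquely as
\begin{equation}\label{eq:paulsen}
\begin{pmatrix}1\otimes\alpha&L(U_n)\\L(U_n)^*&1\otimes\beta\end{pmatrix},
\end{equation}
where $\alpha,\beta\in C$ are self-adjoint and $L\colon R_n\to C\rtimes G$ is a
graded linear map, applied entrywise.

We apply the hypothesis to the unitary
\[
X_n\coloneqq\begin{pmatrix}0&U_n\\(U_n^\circ)^*&0\end{pmatrix}\in\sS^n(A^+).
\]
It gives a path $W_n(s)$, $s\in[0,1]$, of $\frac1n$-unitaries in
$\sS^n(M_{k_n}(B^+))$ from $\varphi^+(X_n)\oplus1$ to $X_n^\circ\oplus1$. Set
\[
C_n\coloneqq C\bigl([0,1]\times[-1,1],M_{2k_n}(B^+)\bigr),\qquad
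Y_n(s,r)\coloneqq\begin{pmatrix}r&\sqrt{1-r^2}\,W_n(s)\\
\sqrt{1-r^2}\,W_n(s)^*&-r\end{pmatrix},
\]
where this last block decomposition refers to $M_{2k_n}=M_2(M_{k_n})$. Then $Y_n$
is a self-adjoint element of $\sS^n(C_n)$ with $\|Y_n^2-1\|\leq\frac1n$. Let
$\alpha_n$, $\beta_n$, $L_n$ be its data as in~\eqref{eq:paulsen}.

The elements $\alpha_n$, $\beta_n$, and $L_n(x)$ for $x\in\Lambda_n$ have norm at
most $2$. They define self-adjoint elements $\alpha,\beta$ of the $G$-algebra
$C_\infty\coloneqq\prod_nC_n/\bigoplus_nC_n$, and a graded linear map
$L\colon R\to C_\infty\rtimes G$. Explicitly, if $x$ has degree $g$ and
$L_n(x)=c_nu_g$ for large $n$, then $L(x)=[(c_n)_n]u_g$.

\textbf{Claim 1.} These data satisfy~\eqref{eq:relations}. Indeed, for
$x,y\in\Lambda_n$ the homogeneous elements
\[
\alpha_n^2+L_n(x)L_n(x)^*-1,\qquad\alpha_nL_n(x)+L_n(x)\beta_n,\qquad
\tfrac12\bigl(L_n(1)^*L_n(y)-L_n(x)^*L_n(xy)\bigr)
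\]
are entries of $Y_n^2-1$, so their norms tend to zero.

Let $\Psi$ be the $*$-homomorphism provided by Lemma~\ref{lem:relations}. We can
restrict it to a side of the rectangle $[0,1]\times[-1,1]$ by restricting the
functions in each $C_n$.

\textbf{Claim 2.} For $x\in A\rtimes G$ and $f\in C_0(-1,1)$, the element
$\Psi(f\otimes x)$ restricts to $f(r)\varphi(x)\oplus0$ on the side $s=0$, and to
zero on the other three sides. Indeed, on the sides $r=\pm1$ we have $L_n=0$, and
we apply~\eqref{eq:Psi}. On the side $s=0$, the element $Y_n$ is a direct sum
corresponding to $\varphi^+(X_n)\oplus1$. On the second summand $L_n=0$, and on the
first one
\[
\alpha_n=\begin{pmatrix}r&0\\0&-r\end{pmatrix},\qquad
L_n(x)=\sqrt{1-r^2}\begin{pmatrix}0&\varphi^+(x)\\x^\circ&0\end{pmatrix}.
\]
By~\eqref{eq:Psi} and continuity, $\Psi(f\otimes x)$ restricts to
$f(r)\varphi^+(x)\oplus f(-r)x^\circ\oplus0$ for all $x\in A^+\rtimes G$. On the
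side $s=1$ the same holds with $x^\circ$ in place of $\varphi^+(x)$. Since
$x^\circ=0$ for $x\in A\rtimes G$, the claim follows.

By Claim~2, $\Psi$ restricts to a graded $*$-homomorphism between the algebraic
crossed products of $\Sigma A$ and of the ideal
\[
Q\coloneqq\prod_n\Cone(M_{2k_n}(\Sigma B^+))\Big/
\bigoplus_n\Cone(M_{2k_n}(\Sigma B^+))\subset C_\infty.
\]
Lemma~\ref{lem:takai} turns it into an equivariant $*$-homomorphism
\[
\Sigma A\otimes\KK\to Q\otimes\KK\to
\prod_n\Cone(M_{2k_n}(\Sigma B^+\otimes\KK))\Big/
\bigoplus_n\Cone(M_{2k_n}(\Sigma B^+\otimes\KK)).
\]
It satisfies the hypothesis of Lemma~\ref{lem:criterion} for
$\psi=\Sigma(\iota\circ\varphi)\otimes\id$, where $\iota\colon B\to B^+$ is the
inclusion. Hence $\iota\circ\varphi$ is a phantom. As $\iota$ is a split
monomorphism in $E^G$, so is $\varphi$.
\end{proof}

\section{Crossed products and phantom morphisms}\label{sec:main}

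In this section we show that the functors $K^D_*$ detect whether a
$*$-homomorphism is trivial on controlled unitaries. We begin with two general
lemmas, each of which will be used twice.

\subsection{Linearization and separation}

\begin{lem}\label{lem:linear}
Let $\cB$ be a unital $C^*$-algebra, and let $V\subset\cB$ be a linear subspace
which contains $1$ and generates a dense subalgebra. Let $x_0,x_1\in M_n(V)$ be
invertible matrices with the same class in $K_1(\cB)$. Then, for some $N$, the
matrices $x_0\oplus1$ and $x_1\oplus1$ are joined by a piecewise linear path in
$M_N(V)$ consisting of invertible elements of $M_N(\cB)$.
\end{lem}

\begin{proof}
After increasing $n$, we can join $x_0$ and $x_1$ by a piecewise linear path $x_s$
of invertible matrices over the algebra generated by $V$. Choose products
$w_0=1,w_1,\dots,w_l$ of elements of $V$ whose span contains all entries of the
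vertices of this path, and such that $w_j=v_jw_{i(j)}$ for $j\geq1$, with
$v_j\in V$ and $i(j)<j$. We can write $x_s=\sum_j\gamma_j(s)w_j$ with piecewise
linear maps $\gamma_j\colon[0,1]\to M_n(V)$ such that $\gamma_j(0)=\gamma_j(1)=0$
for $j\geq1$.

Let $T_s\in M_{l+1}(M_n(V))$ be the matrix whose zeroth row is
$(\gamma_0(s),\dots,\gamma_l(s))$, and whose $j$th row, for $j\geq1$, has $1$ in
position $j$, $-v_j$ in position $i(j)$, and zeros elsewhere. Deleting the zeroth
row and column leaves a lower unitriangular matrix, whose Schur complement in
$T_s$ is $x_s$. So $T_s$ is invertible. For $s=0,1$ it is lower triangular with
diagonal $x_s\oplus1$, and the segment joining it to its diagonal consists of
invertible matrices.
\end{proof}

The next lemma is a theorem of alternatives of the kind used in~\cite{MT,IH}.

\begin{lem}\label{lem:separation}
Let $C\subset\cA$ be a unital inclusion of $C^*$-algebras, and let $F_i$ and
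$F_i'$, $i=1,\dots,l$, be $n\times k$ matrices over $\cA$. Then one of the following
holds:
\begin{enumerate}[label=\textup{(\alph*)}]
\item there is a self-adjoint $\Pi\in M_n(C)$ such that
$F_i^*\Pi F_i-(F_i')^*\Pi F_i'>0$ for all $i$;
\item there are a unital representation of $\cA$ on a Hilbert space $H$, vectors
$\xi_1,\dots,\xi_l\in H^k$, not all zero, and a unitary $l\times l$ matrix
$(v_{ij})$ over the commutant of $C$, such that
\[
\sum_jv_{ij}F_j\xi_j=F_i'\xi_i\qquad\text{for all }i,
\]
where $v_{ij}$ acts diagonally on $H^n$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that (a) fails. Then the tuples $(F_i^*\Pi F_i-(F_i')^*\Pi F_i')_i$, with
$\Pi$ self-adjoint, form a real subspace of the self-adjoint part of
$M_k(\cA)^{\oplus l}$ which misses the open cone of positive invertible elements.
By the Hahn--Banach theorem, some nonzero positive functional vanishes on this
subspace. By the GNS construction, the functional has the form
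$(z_i)_i\mapsto\sum_i\langle z_i\xi_i,\xi_i\rangle$ for a unital representation of
$\cA$ on $H$ and vectors $\xi_i\in H^k$.

Regard $(F_i\xi_i)_i$ and $(F_i'\xi_i)_i$ as $n$-tuples $(\zeta_p)_p$ and
$(\zeta_p')_p$ of vectors in $H^l$. The vanishing of the functional means that
\[
\langle c\zeta_p,\zeta_q\rangle=\langle c\zeta_p',\zeta_q'\rangle
\qquad\text{for all }c\in C\text{ and all }p,q.
\]
Hence $\sum_pc_p\zeta_p\mapsto\sum_pc_p\zeta_p'$ defines a partial isometry $w$ on
$H^l$ which commutes with $C$. To obtain (b), replace $H$ by $H\oplus H$ and $\xi_i$
by $\xi_i\oplus0$, and take the unitary
\[
v\coloneqq\begin{pmatrix}w&1-ww^*\\1-w^*w&w^*\end{pmatrix}.\qedhere
\]
\end{proof}

\subsection{Test algebras}

Fix a control system $\sS$ and a number $0<\rho<1$.

\begin{defn}
For a unital $G$-algebra $C$, we introduce:
\begin{itemize}
\item the universal unital $C^*$-algebra $\cG(C)$ generated by $\cA(C)$ and a
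contraction $a$ which commutes with $C$;
\item the linear map
\[
\lambda\colon\cA(C)\to\cG(C),\qquad\lambda(x)\coloneqq\nu(x-\rho\,axa^*)\nu,
\qquad\text{where }\nu\coloneqq(1-\rho\,aa^*)^{-1/2};
\]
\item the closed subalgebra $\cB(C)\subset\cG(C)$ generated by $\lambda(\sS(C))$;
\item the universal unital $C^*$-algebra $\cH(C)$ generated by $\cG(C)$ and a
unitary $t$ which commutes with $\cB(C)$.
\end{itemize}
\end{defn}

All of these are natural in $C$. The map $\lambda$ is a unital $C$-bimodule map
which preserves adjoints, so $\cB(C)$ is a $C^*$-subalgebra containing $C$. We apply
$\lambda$ to matrices entrywise. If $X\in M_k(\sS(C))$ is unitary, then $\lambda(X)$
is invertible, since $\|\rho\,aXa^*\|<1$.

\begin{lem}\label{lem:test}
There is a separable unital $G$-algebra $D$, depending only on $\sS$ and $\rho$, such
that $\cH(C)\cong(D\otimes C)\rtimes G$ naturally in $C$.
\end{lem}

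\begin{proof}
Let $D$ be the universal unital $C^*$-algebra generated by a unital copy of $M_m$,
contractions $a_h$, and unitaries $t_h$, for $h\in G$, subject to the relations
\begin{equation}\label{eq:D}
t_h\,\omega_{h,g}(v)=\omega_{h,g}(v)\,t_{hg}\qquad\text{for }h,g\in G,\ v\in\sS_g,
\end{equation}
where $\omega_{h,g}(v)\coloneqq\nu_h(v-\rho\,a_hva_{hg}^*)\nu_{hg}$ and
$\nu_h\coloneqq(1-\rho\,a_ha_h^*)^{-1/2}$. Let $G$ act trivially on $M_m$ and by
left translation on the indices $h$.

In a unital representation of $(D\otimes C)\rtimes G$, the operators $a_h$ and $t_h$
are the conjugates of $a\coloneqq a_e$ and $t\coloneqq t_e$ by $u_h$. Such a
representation therefore amounts to a unital representation of $\cA(C)$, together
with a contraction $a$ and a unitary $t$ which commute with $C$ and
satisfy~\eqref{eq:D} for $h=e$. Since
\[
\lambda(v\otimes cu_g)=c\,\omega_{e,g}(v)\,u_g,
\]
the conditions on $t$ say exactly that it commutes with $\lambda(\sS(C))$. So the
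two algebras have the same universal property.
\end{proof}

We call $D$ the \emph{test algebra} of $(\sS,\rho)$. We can now state the main
theorem, whose proof occupies the next subsection.

\begin{thm}\label{thm:main}
A morphism $x\in E^G(A,B)$ is a phantom if and only if $K^D_*(x)=0$ for every
separable $G$-algebra $D$.
\end{thm}

\subsection{Proof of the main theorem}

The purpose of $\lambda$ is to turn mere invertibility into a quantitative
statement.

\begin{prop}\label{prop:rescale}
Let $X_s$, $s\in[0,1]$, be a continuous path in $M_k(\sS(C))$ with unitary
endpoints, such that $\lambda(X_s)$ is invertible for every $s$. Then $X_0$ and $X_1$
are joined by a continuous path of $\varepsilon_\rho$-unitaries in $M_k(\sS(C))$,
where
\[
\varepsilon_\rho\coloneqq\frac{(2-\rho)^2}{\rho}-1.
\]
\end{prop}

\begin{proof}
For a self-adjoint $\Pi=(\Pi_{ij})\in M_2(M_k(C))$ and $Z\in M_k(\cA(C))$, write
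\[
\Pi[Z]\coloneqq\begin{pmatrix}1\\Z\end{pmatrix}^{*}\Pi
\begin{pmatrix}1\\Z\end{pmatrix}
=\Pi_{11}+\Pi_{12}Z+Z^*\Pi_{21}+Z^*\Pi_{22}Z.
\]

\textbf{Claim.} For each $X=X_s$, there is $\Pi$ such that
\begin{equation}\label{eq:four}
\Pi[X]>0,\qquad\Pi_{22}>0,\qquad\Pi[\rho X]<0,\qquad\Pi[0]<0.
\end{equation}
Indeed, apply Lemma~\ref{lem:separation} to $C\subset\cA(C)$ with $l=4$,
\[
F_1=\begin{pmatrix}1\\X\end{pmatrix},\qquad
F_2=\begin{pmatrix}0\\1\end{pmatrix},\qquad
F_3'=\begin{pmatrix}1\\\rho X\end{pmatrix},\qquad
F_4'=\begin{pmatrix}1\\0\end{pmatrix},
\]
and the other four matrices zero. Alternative (a) is~\eqref{eq:four}. In
alternative (b), the upper and lower halves of the equation read
\[
v(\xi_1,0,0,0)=(0,0,\xi_3,\xi_4),\qquad v(X\xi_1,\xi_2,0,0)=(0,0,\rho X\xi_3,0).
\]
The contraction $a\coloneqq v_{31}^*$ commutes with $C$, so it extends the given
representation to $\cG(C)$. The first equality gives $\xi_3=a^*\xi_1$. Applying
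$v^*$ to the second gives $X\xi_1=\rho\,aX\xi_3$. Thus $(X-\rho\,aXa^*)\xi_1=0$, and
the invertibility of $\lambda(X)$ forces $\xi_1=0$. The two equalities then give
$\xi_3=\xi_4=0$ and $\xi_2=0$. This excludes (b) and proves the claim.

Conditions~\eqref{eq:four} are convex in $\Pi$ and open in $X$, and for unitary $X$
they are satisfied by $\diag(-\rho,1)$. By a partition of unity on $[0,1]$, we can
choose solutions $\Pi$ which depend continuously on $s$ and equal $\diag(-\rho,1)$
at $s=0,1$. Suppressing $s$, define
\[
c\coloneqq-\Pi_{22}^{-1}\Pi_{21},\qquad T\coloneqq c^*\Pi_{22}c-\Pi_{11}>0,\qquad
\Theta(Z)\coloneqq\Pi_{22}^{1/2}(Z-c)T^{-1/2}.
\]
Completing the square gives $\Pi[Z]=T^{1/2}(\Theta(Z)^*\Theta(Z)-1)T^{1/2}$. Hence
\[
\Theta(X)^*\Theta(X)\geq1,\qquad\|\Theta(\rho X)\|\leq1,\qquad\|\Theta(0)\|\leq1.
\]
Since $\Theta$ is affine, $\rho\,\Theta(X)=\Theta(\rho X)-(1-\rho)\Theta(0)$, and
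this element has norm at most $2-\rho$.

Set $W_s\coloneqq\sqrt\rho\,\Theta(X_s)$. This is a continuous path from $X_0$ to
$X_1$. It lies in $M_k(\sS(C))$, because $\Pi_{22}$, $c$ and $T$ belong to $M_k(C)$.
By the estimates above,
\[
\rho\leq W_s^*W_s\leq(2-\rho)^2/\rho.
\]
The projection $1-W_s(W_s^*W_s)^{-1}W_s^*$ is continuous in $s$ and vanishes at
$s=0$, so it vanishes identically. Thus $W_s$ is invertible, and $W_sW_s^*$ obeys the
same bounds. It remains to note that $1-\rho\leq\varepsilon_\rho$.
\end{proof}

\begin{prop}\label{prop:trivial}
Let $\varphi\colon A\to B$ be an equivariant $*$-homomorphism of separable
$G$-algebras such that $K^D_*(\varphi)=0$ for every test algebra $D$. Then $\varphi$
is trivial on controlled unitaries.
\end{prop}

\begin{proof}
Let a control system $\sS$, a unitary $X\in\sS(A^+)$, and $\varepsilon>0$ be given.
Choose $\rho<1$ with $\varepsilon_\rho\leq\varepsilon$, and let $D$ be the test
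algebra of $(\sS,\rho)$. Lemma~\ref{lem:test} and split exactness give
\[
K_*(\cH(A^+))\cong K^D_*(A)\oplus K^D_*(\CC).
\]
The maps induced by $\varphi^+$ and $0^+$ vanish on the first summand and agree on
the second. So they coincide on $K_*(\cH(A^+))$. By Theorem~\ref{thm:tech}, proved
in the next section, $K_1(\cB(C))$ embeds in $K_0(\cH(C))\oplus K_1(\cH(C))$
naturally in $C$. Hence $\varphi^+$ and $0^+$ also induce the same map on
$K_1(\cB(A^+))$, and in particular
\[
[\lambda(\varphi^+(X))]=[\lambda(X^\circ)]\qquad\text{in }K_1(\cB(B^+)).
\]

Apply Lemma~\ref{lem:linear} to $V=\lambda(\sS(B^+))$. We obtain a piecewise linear
path of invertible matrices in $M_k(V)$ from $\lambda(\varphi^+(X)\oplus1)$ to
$\lambda(X^\circ\oplus1)$. Lifting its vertices through $\lambda$ and interpolating
linearly gives a path $X_s$ in $M_k(\sS(B^+))$ from $\varphi^+(X)\oplus1$ to
$X^\circ\oplus1$, with every $\lambda(X_s)$ invertible. Now use
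Proposition~\ref{prop:rescale}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $K^D_*(x)=0$ for all $D$. By Lemma~\ref{lem:strict}, we may assume that
$x$ is the class of an equivariant $*$-homomorphism. It is a phantom by
Propositions~\ref{prop:trivial} and~\ref{prop:phantom}.

Conversely, let $x$ be a phantom. By Theorem~\ref{thm:BD}, $A$ is the homotopy
colimit of a sequence $(A_n)_n$ for which the morphisms $A_n\to A$ are compact.
Their composites with $x$ vanish, and $K^D_*(A)=\varinjlim K^D_*(A_n)$. Hence
$K^D_*(x)=0$.
\end{proof}

\subsection{The equivalence theorem and applications}\label{subsec:appl}

The main theorem has the following consequence, which is the form in which we
apply it.

\begin{thm}\label{thm:whitehead}
A morphism $x\in E^G(A,B)$ is invertible if and only if the induced map
\[
K_*((D\otimes A)\rtimes G)\to K_*((D\otimes B)\rtimes G)
\]
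is bijective for every separable $G$-algebra $D$.
\end{thm}

\begin{proof}
Necessity is clear. If all these maps are bijective, then the cone $Z$ of $x$
satisfies $K^D_*(Z)=0$ for all $D$. By Theorem~\ref{thm:main}, $\id_Z$ is a phantom.
By Theorem~\ref{thm:BD}, $\id_Z=\id_Z\circ\id_Z=0$. So $Z\cong0$ and $x$ is
invertible.
\end{proof}

\subsubsection*{The strong Baum--Connes conjecture}

We first treat a single action, for which the group itself need not satisfy any
conjecture.

\begin{thm}\label{thm:BC}
For a countable group $G$ and a separable $G$-algebra $A$, the following are
equivalent:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\mu_{D\otimes A}$ is surjective for every separable $G$-algebra $D$;
\item $\mu_{D\otimes A}$ is bijective for every separable $G$-algebra $D$;
\item $\sd\otimes A\colon\sP\otimes A\to A$ is invertible in $E^G$;
\item $A$ belongs to the localizing subcategory of $E^G$ generated by the
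$G$-algebras induced from finite subgroups.
\end{enumerate}
\end{thm}

\begin{proof}
Assume (i). By~\eqref{eq:N} we have $\sP\otimes\sN\cong0$, so the domain of
$\mu_{D\otimes\sN\otimes A}$ is zero. Surjectivity gives $K^D_*(\sN\otimes A)=0$,
and (ii) follows from the long exact sequence. Clearly (ii) implies~(i).

Since $\mu_{D\otimes A}=K^D_*(\sd\otimes A)$, the equivalence of (ii) and (iii) is
Theorem~\ref{thm:whitehead}.

Condition (iii) implies (iv), because $\sP\otimes A\in\langle\mathcal{CI}\rangle$.
Conversely, the objects $A$ with $\sN\otimes A\cong0$ form a localizing subcategory
of $E^G$, which contains the induced algebras by~\eqref{eq:N}. So (iv)
implies~(iii).
\end{proof}

Taking $A=\CC$, we obtain the result announced in the introduction. For the last
condition, note that if $\sd$ is invertible, then so is every $\sd\otimes A$.

\begin{cor}\label{cor:BC}
For a countable group $G$, the following are equivalent:
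\begin{enumerate}[label=\textup{(\roman*)}]
\item $G$ satisfies the Baum--Connes conjecture with coefficients for maximal
crossed products;
\item the Dirac morphism is invertible in $E^G$, that is, $\gamma=1$ in $E^G$;
\item $E^G$ is generated, as a localizing subcategory, by the $G$-algebras induced
from finite subgroups.
\end{enumerate}
\end{cor}

\subsubsection*{Other functors}

By Corollary~\ref{cor:BC}, the maximal conjecture implies the analogous isomorphism
conjecture for every functor on $E^G$. For example, it implies that the dual assembly
map
\[
E_*(A\rtimes G,B)\to E_*((\sP\otimes A)\rtimes G,B)
\]
is bijective for every separable $G$-algebra $A$ and every separable $C^*$-algebra
$B$.

Likewise, let $\rtimes_\tau$ be an exact and Morita compatible crossed product in the
sense of Baum, Guentner and Willett. It defines a functor
$E^G\to E$~\cite[Section~4]{BGW}. So the maximal conjecture implies that $\sd$
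induces an $E$-equivalence
\[
(\sP\otimes A)\rtimes_\tau G\to A\rtimes_\tau G
\]
for every separable $G$-algebra $A$. When $G$ is exact, this applies to the reduced
crossed product.

\section{Technical theorem}\label{sec:tech}

It remains to prove the injectivity statement used in
Proposition~\ref{prop:trivial}. Let $\cB\subset\cG$ be a unital inclusion of
$C^*$-algebras. Let $\cH$ be its \emph{HNN extension}, the universal unital
$C^*$-algebra generated by $\cG$ and a unitary $t$ which commutes with $\cB$. The
substitutions $t\mapsto\pm1$ define two retractions $\cH\to\cG$.

\begin{thm}\label{thm:tech}
The homomorphism
\[
K_0(\cB)\to K_1(\cH),\qquad[p]\mapsto[tp+1-p]
\]
is injective. Moreover, there is an injective homomorphism
$K_1(\cB)\to K_0(\cH)\oplus K_1(\cH)$ which is natural for unital $*$-homomorphisms
of pairs $(\cG,\cB)$.
\end{thm}

This is a fragment of the HNN form of the exact sequence conjectured by
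Cuntz~\cite{Cun} for amalgamated free products. For such sequences in the presence
of conditional expectations, see~\cite{Ued,FG}. We have no conditional expectation at
our disposal, so we give a direct proof. It follows the pattern of the elementary
proof of Bott periodicity~\cite{AB}, with the spectral projection of a linear loop
replaced by a separating quadratic form.

\subsection{Separating forms}

For $F,F'\in M_n(\cG)$, a \emph{separating form} is a self-adjoint $\Pi\in M_n(\cB)$
such that $F^*\Pi F-(F')^*\Pi F'>0$.

\begin{lem}\label{lem:form}
If $tF-F'$ is invertible in $M_n(\cH)$, then a separating form exists, and every
separating form is invertible.
\end{lem}

\begin{proof}
Apply Lemma~\ref{lem:separation} to $\cB\subset\cG$ with $l=1$. In alternative (b),
the substitution $t\mapsto v$ would give a representation of $\cH$ in which $tF-F'$
has nonzero kernel. So a separating form exists.

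For any separating form $\Pi$, the real part of $(F+F')^*\Pi(F-F')$ equals
$F^*\Pi F-(F')^*\Pi F'>0$. Hence this product is invertible. The two retractions show
that $F+F'$ and $F-F'$ are invertible, and therefore so is $\Pi$.
\end{proof}

\subsection{Proof of the technical theorem}

\begin{proof}[Proof of Theorem~\ref{thm:tech}]
The map is well defined because $t$ commutes with $\cB$. Let $p_0$ and $p_1$ be
projections over $\cB$ with the same image in $K_1(\cH)$. Apply
Lemma~\ref{lem:linear} to $V=\cG+t\cG+t^*\cG\subset\cH$. After padding $p_0$ and $p_1$
with zeros, we obtain continuous paths $x_s,y_s,z_s\in M_n(\cG)$ such that
$x_s+ty_s+t^*z_s$ is invertible for all $s$, and
\[
(x_s,y_s,z_s)=(1-p_s,\,p_s,\,0)\qquad\text{for }s=0,1.
\]
Set
\[
F_s\coloneqq\begin{pmatrix}y_s&0\\x_s&1\end{pmatrix},\qquad
F_s'\coloneqq\begin{pmatrix}0&1\\-z_s&0\end{pmatrix}.
\]
Then $tF_s-F_s'$ is invertible, since
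\[
\begin{pmatrix}1&0\\t&1\end{pmatrix}(tF_s-F_s')
=\begin{pmatrix}ty_s&-1\\t(x_s+ty_s+t^*z_s)&0\end{pmatrix}.
\]
By Lemma~\ref{lem:form}, there is a separating form for every $s$. For $s=0,1$ we can
take $\Pi_s\coloneqq\diag(2p_s-1,\,2)$, because
\[
F_s^*\Pi_sF_s-(F_s')^*\Pi_sF_s'
=p_s\begin{pmatrix}1&0\\0&1\end{pmatrix}
+(1-p_s)\begin{pmatrix}2&2\\2&3\end{pmatrix}>0.
\]
The defining inequality is convex in $\Pi$ and open in $s$. A partition of unity
therefore yields a continuous path of separating forms $\Pi_s\in M_{2n}(\cB)$ with
these endpoints. They are invertible by Lemma~\ref{lem:form}, so their positive
spectral projections form a continuous path from $p_0\oplus1$ to $p_1\oplus1$. Hence
$[p_0]=[p_1]$ in $K_0(\cB)$, which proves the first statement.

The HNN extension of $\cB\otimes C(\mathbb{T})\subset\cG\otimes C(\mathbb{T})$ is
$\cH\otimes C(\mathbb{T})$. The first statement and Bott periodicity thus give natural
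injections
\[
K_1(\cB)\to K_0(\cB\otimes C(\mathbb{T}))\to K_1(\cH\otimes C(\mathbb{T}))
\cong K_0(\cH)\oplus K_1(\cH).\qedhere
\]
\end{proof}

\end{document}
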